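\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathbf F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\su}{\mathsf u}
\newcommand{\sn}{\mathsf n}
\newcommand{\sff}{\mathsf f}
\newcommand{\spp}{\mathsf p}
\newcommand{\se}{\mathsf e}
\newcommand{\sL}{\mathsf L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}

\begin{document}

\title{Modified scattering for cubic defocusing dispersive equations with nonlocalized data}
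\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One dimensional cubic dispersive flows exhibit modified scattering when the initial data is small and localized. Without localization, small solutions of defocusing problems are known to be global, but to scatter only in the weak sense of $L^6$ and bilinear $L^2$ bounds. We prove that for sufficiently regular solutions these bounds imply modified scattering. The result holds for general convex dispersion relations, and for general defocusing cubic nonlinearities which are real on the resonant set. It requires no spatial decay, no smallness and no conservation law. The proof rests on an approximate Lax pair, which exists for every such equation, and on a space-time bound below the Strichartz exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Linear dispersive waves on the line decay like $t^{-1/2}$, so a cubic nonlinearity acts on them as a potential of size $1/t$. This is not integrable in time, and nonlinear solutions do not approach linear ones. What one expects instead is \emph{modified scattering}: along each ray the rescaled amplitude converges, while the phase drifts on a logarithmic time scale.

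For general equations there are two kinds of results in this direction.
\begin{itemize}
\item If the data is small and localized, then modified scattering holds, see Ifrim and Tataru~\cite{IT-wp}.
\item If the data is only small in a Sobolev space and the equation is defocusing, then the solution is global and satisfies Strichartz and bilinear bounds, see \cite{IT1,IT4,IMT}. These bounds do not provide an asymptotic state.
\end{itemize}
In this article we obtain the conclusion of the first theory in the setting of the second.

\subsection{The model problem}
We consider the evolution
\begin{equation}\label{main}
i\partial_t u-A(D)u=Q(u,\bar u,u),\qquad u(0)=u_0,
\end{equation}
for $u:\R^+\times\R\to\mathbb C$. The multiplier $A(D)$ has symbol $a(\xi)$. The translation invariant trilinear form $Q$ has symbol $q(\xi_1,\xi_2,\xi_3)$, symmetric in $\xi_1,\xi_3$, where $q=1$ corresponds to $|u|^2u$. We call a smooth function \emph{tempered} if each of its derivatives grows at most polynomially. Our hypotheses are as follows.
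\begin{enumerate}[label=(H\arabic*)]
\item \emph{Dispersion.} The symbol $a$ is real, $a''>0$, and $a$, $1/a''$ are tempered.
\item \emph{Regularity.} The symbol $q$ is tempered.
\item \emph{Conservative resonances.} $q(\xi,\xi,\eta)\in\R$ for all $\xi,\eta$.
\item \emph{Defocusing character.} $q_0(\xi):=q(\xi,\xi,\xi)>0$.
\end{enumerate}
Condition (H3) holds for all Hamiltonian flows and for all real symbols. It does not imply any conservation law.

Let $\V=a'(\R)$. For $v\in\V$ define $\xi_v$ by $a'(\xi_v)=v$, and set $\phi(v)=v\xi_v-a(\xi_v)$. By convention $e^{it\phi(v)}=0$ for $v\notin\V$. Fix an even function $0\le\chi_0\in C_0^\infty$ with integral one. Following \cite{IT-NLS,IT-wp}, we test the solution by wave packets,
\begin{equation}\label{gamma}
\gamma(t,v)=\la u,\mathbf u_v\ra_{L^2},\qquad \mathbf u_v=\chi_0\Big(\frac{x-vt}{\sqrt t}\Big)e^{it\phi(x/t)}.
\end{equation}
For small localized data, $u$ is close to $t^{-1/2}\gamma e^{it\phi}$, and $\gamma$ nearly solves the asymptotic equation
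\begin{equation}\label{ode}
i\partial_t\gamma=t^{-1}q_0(\xi_v)|\gamma|^2\gamma .
\end{equation}

\begin{question}
Does this description remain valid if the initial data is not localized?
\end{question}

There are two obstructions. The vector field $x-tA'(D)$, on which the localized theory is based, can no longer be applied to $u$. Moreover, a small Sobolev norm does not prevent mass from concentrating on arbitrarily short velocity intervals, where the dynamics is that of large solutions.

\subsection{Earlier work}
The results closest to ours fall into three groups.
\begin{itemize}
\item[A.] \emph{Localized data.} For the cubic NLS, small data modified scattering was proved in \cite{HN,LS,KP,IT-NLS}. General symbols $a,q$ are treated in \cite{IT-wp}. Deift and Zhou used inverse scattering for large data \cite{DZ}, and also for high order perturbations of the NLS \cite{DZp}.
\item[B.] \emph{Nonlocalized data, weak scattering.} Ifrim and Tataru conjectured that small data for cubic defocusing flows yield global dispersive solutions. They proved this for Schr\"odinger dispersion in \cite{IT1} and for general dispersion relations in \cite{IT4}. See \cite{IMT} for negative regularity.
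\item[C.] \emph{Nonlocalized data, the integrable case.} For the defocusing cubic NLS with $L^2$ data, Chen~\cite{Chen} proved that the rescaled amplitude converges, and constructed a phase from the initial data by inverse scattering. He also showed that the classical asymptotics, with a fixed profile and the phase correction $\ln t$ times its squared modulus, can fail for data in $\bigcap_k H^k$.
\end{itemize}

\subsection{The main results}
Let $u^{[k]}=\la D\ra^ku$. We say that a solution $u\in C(\R^+;H^N)$ is \emph{dispersive of order $N$} if
\begin{equation}\label{disp}
u^{[N]}\in L^\infty_tL^2_x\cap L^6_{t,x},\qquad
\sup_{h\in\R}\big\|\partial_x\big(u^{[N]}\,\overline{u^{[N]}}(\cdot+h)\big)\big\|_{L^2_{t,x}}<\infty .
\end{equation}
This is the notion of scattering in \cite{IT1,IT4}, at high regularity.

\begin{theorem}\label{t:main}
Assume (H1)--(H4). There is $N=N(a,q)$ such that for each dispersive solution of order $N$, of any size, there is a function $0\le W\in L^2(\V)$ with the following properties as $t\to\infty$.

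a) Approximate profile:
\[
\|u(t,x)-t^{-1/2}\gamma(t,x/t)e^{it\phi(x/t)}\|_{L^2_x}\to0 .
\]

b) Convergence of the amplitude: $|\gamma(t)|\to W$ in $L^2(\V)$, and $|\hat u(t,\xi)|^2d\xi\to W(a'(\xi))^2a''(\xi)\,d\xi$ weakly.

c) The asymptotic equation: for each $\tau>1$,
\[
\big\|\gamma(\tau t,v)-e^{-iq_0(\xi_v)W(v)^2\ln\tau}\gamma(t,v)\big\|_{L^2_v(\V)}\to0 .
\]
\end{theorem}

Thus \eqref{ode} governs the solution over each bounded increment of $\ln t$. In view of Chen's example, one cannot expect these increments to add up to a single solution of \eqref{ode}.

The proof relies on a bound of independent interest. By Knapp's example, it is false for the linear flow.

\begin{theorem}\label{t:str}
There is $\delta>0$ such that, for $u$ as in Theorem~\ref{t:main} and every $P\in C_0^\infty(\R)$, we have $P(D)u\in L^{6-\delta}(\R^+\times\R)$.
\end{theorem}

For small data, \eqref{disp} is supplied by \cite[Theorem~2]{IT4} and the remark on higher regularity which follows it. The hypotheses there are that $a''\approx\la\xi\ra^\sigma$ with symbol type bounds, that $q,\nabla q$ are real on the diagonal, and that
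\begin{equation}\label{class}
\begin{gathered}
|\partial^\alpha q|\lesssim\prod_j\la\xi_j\ra^{\mu-\alpha_j},\qquad q_0\gtrsim\la\xi\ra^{3\mu},\qquad\text{with either}\\
\sigma>-1,\quad\tfrac13(\sigma+1)\le\mu<\sigma+1,\qquad\text{or}\qquad\sigma<-1,\quad\tfrac23(\sigma+1)\le\mu\le0 .
\end{gathered}
\end{equation}
Let $s_c=(3\mu-\sigma-1)/2$ and let $k$ be large. The conclusion is that data in $H^k$ with small $H^{s_c}$ norm yield global solutions, whose dyadic pieces satisfy
\[
\|u_\lambda\|_{L^\infty L^2\cap L^6}\lesssim\lambda^{C-k},\qquad
\sup_h\|\partial_x(u_\lambda\bar u_{\lambda'}(\cdot+h))\|_{L^2}\lesssim(\lambda\lambda')^{C-k},\qquad C=C(\sigma,\mu).
\]
Summing these bounds gives \eqref{disp}. Since (H3) and the symmetry of $q$ imply that $\nabla q$ is real on the diagonal, we obtain:

\begin{corollary}
Assume that $a''\approx\la\xi\ra^\sigma$ with symbol type bounds, and that (H3) and \eqref{class} hold. Let $k$ be large enough. If $u_0\in H^k$ and $\|u_0\|_{H^{s_c}}$ is small enough, then the solution to \eqref{main} is global and satisfies the conclusions of Theorem~\ref{t:main}.
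\end{corollary}

A simple example is $iu_t-\la D\ra u=|u|^2u$. We note two limitations. We make no attempt to lower the regularity. Also, (H3) is stronger than the conservative conditions in \cite{IT-wp,IT4}, and we do not treat flows in which transversal waves exchange mass at the cubic level.

\subsection{An overview of the paper}
Equation \eqref{main} is not integrable, and differs from the NLS already in its linear and cubic terms. Nevertheless, in Section~\ref{s:lax} we construct a Lax pair whose curvature is integrable in space-time, except for one quintic term. This is in the spirit of Kodama's formal normal forms \cite{Kod}, and uses the division arguments of \cite{IT-wp,IT1}. The price is a spectral problem which depends nonlinearly, and not analytically, on the spectral parameter. We study it in Section~\ref{s:spec}.

In Section~\ref{s:mor} we prove Theorem~\ref{t:str}. We apply the interaction Morawetz method of \cite{PV,IT1} to densities built from the spectral problem; related densities appear in \cite{HGKV}. In Section~\ref{s:data} this controls the quintic term. We then show that the scattering data converge, by tracking their evolution as in \cite{DZp}.

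Section~\ref{s:wp} returns to wave packets. We rescale at a typical ray, identify the limit with the self-similar solution of Its \cite{Its}, and use the total mass to get strong convergence. In the integrable case, this last scheme was used in \cite{Chen}.

\section{An approximate Lax pair}\label{s:lax}

We fix the solution $u$ and a compact interval $I$; implicit constants may depend on both. The spectral parameter is $z=\lambda+i\kappa$, with $\lambda\in I$ and $0\le\kappa\le2$. Square brackets denote divided differences, $\M$ is the uncentered maximal function in $x$, and $\Hh$ is the Hilbert transform. The Fourier transform is unitary, and $\sigma_1,\sigma_3$ are the Pauli matrices.

\subsection{Multilinear forms}
Our forms are translation invariant, with alternating arguments $u,\bar u$. Their symbols may depend on $z$. We call a form \emph{admissible} if its symbol has a sufficiently large, fixed number of derivatives in $(\xi,z)$, all polynomially bounded.

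Only finitely many such forms occur. So we may fix $n=n(a,q)$ such that each of them, expressed in terms of $u^{[n-2]}$, has a kernel bounded by $\prod K(y_j)$, where $K=\la y\ra^{-2}$. We take $N\gg n$ and set
\[
\su=K*|u^{[n]}|,\qquad
\sn=\iint K(y_1)K(y_2)\big|\partial_x\big(u^{[n]}(x-y_1)\overline{u^{[n]}}(x-y_2)\big)\big|\,dy,\qquad
\sff=\su^6+\sn^2 .
\]
A form of degree $k$ is $O(\su^k)$. A factor $\xi_i-\xi_j$ in its symbol, with $i-j$ odd, replaces $\su^2$ by $\sn$. This may be used for two disjoint pairs at once.

The bilinear bound in \eqref{disp} persists if the factors are convolved with integrable kernels. Hence
\[
\su\in L^\infty_tL^2_x\cap L^\infty_{t,x},\qquad \sff\in L^1_{t,x},\qquad |\partial_x\su|\lesssim\su .
\]
Since $\su$ is Lipschitz and lies in $L^6_{t,x}$, we have $\|\su(t)\|_{L^\infty}\to0$. From now on we restrict to times $t\ge T$ for which this norm is small.

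For four frequencies let $\Delta f=f(\xi_1)-f(\xi_2)+f(\xi_3)-f(\xi_4)$, $\eta=\xi_1-\xi_4$ and $\eta'=\xi_1-\xi_2$. On $\Delta\xi=0$ we have
\begin{equation}\label{factor}
a[\xi_1,\xi_2]-a[\xi_3,\xi_4]=\eta a_2,\qquad \Delta a=\eta\eta'a_2 ,
\end{equation}
where $a_2$ is an average of $a''$. In particular $1/a_2$ is tempered.

\begin{lemma}\label{l:div}
a) An admissible quartic form whose symbol vanishes on the diagonal equals $\partial_tB+\partial_xB'+O(\sff)$, with admissible quartic forms $B,B'$.

b) A quartic form whose symbol on $\Delta\xi=0$ is $\eta^2m$ or $\eta\eta'm$, with $m$ admissible, has integral $O(1)$ over any time strip. This is uniform under separate translations of its four arguments.
\end{lemma}

\begin{proof}
Multiples of $\Delta\xi$ are $x$ derivatives. On $\Delta\xi=0$, the exchange $(\xi_1,\xi_2)\leftrightarrow(\xi_3,\xi_4)$ changes the signs of $\eta$ and $\eta'$. So after symmetrization, the symbol in a) is a combination of $\eta^2,\eta'^2,\eta\eta'$.

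Now $\eta^2=-(\xi_1-\xi_4)(\xi_3-\xi_2)$ gives $O(\sn^2)$, and similarly for $\eta'^2$. By \eqref{factor}, $\eta\eta'$ gives the time derivative of a quartic form, plus $O(\su^6)$. The same two observations prove b).
\end{proof}

\subsection{The construction}
Choose a real $b\in C_0^\infty$ with $b=\sqrt{q_0/a''}$ near $I$, and let $u_b=b(D)u$. Let $a(z)=\sum_{j\le M}(i\kappa)^ja^{(j)}(\lambda)/j!$, with $M$ large. We look for matrices
\[
U=\begin{pmatrix}-\frac i2(z+\theta)&\tilde p\\ p&\frac i2(z+\theta)\end{pmatrix},\qquad
V=\begin{pmatrix}\frac i2(a(z)+\vartheta)&\tilde g\\ g&-\frac i2(a(z)+\vartheta)\end{pmatrix}
\]
with small curvature $\F=U_t-V_x+[U,V]$. Subscripts below indicate the degree in $u$.

\begin{proposition}\label{p:lax}
There are admissible forms $p=u_b+p_3$, $\tilde p=\bar u_b+\tilde p_3$, $g=g_1+g_3+g_5$, $\tilde g=\tilde g_1+\tilde g_3+\tilde g_5$, $\theta=\theta_2+\theta_4$ and $\vartheta=\vartheta_2+\vartheta_4$ with the following properties.
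\begin{enumerate}[label=(\roman*)]
\item For real $z$ we have $\tilde p=\bar p$, $\tilde g=\bar g$, and $\theta,\vartheta$ are real. Also $\partial_{\bar z}U=O(\kappa^{10}\su^2)$.
\item The forms $g_1$ and $\tilde g_1$, acting on $u$ and $\bar u$ respectively, have symbol $-b(\xi)a[\xi,z]$. Moreover
\[
\vartheta_2=a[\xi_1,\xi_2]\theta_2+2b(\xi_1)b(\xi_2)a[\xi_1,\xi_2,z].
\]
\item $\F_{11}=O(\sff)$ and $\F=O(\su^5+\sff)$. For real $z$,
\[
\F_{21}=\overline{\F_{12}}=c(\lambda)|u_b|^4u_b+O(\sff),\qquad |c(\lambda)|\lesssim1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The entries of the curvature are
\[
\begin{gathered}
\F_{21}=p_t-g_x+i(a(z)+\vartheta)p+i(z+\theta)g,\qquad
\F_{12}=\tilde p_t-\tilde g_x-i(a(z)+\vartheta)\tilde p-i(z+\theta)\tilde g,\\
\F_{11}=-\tfrac i2(\theta_t+\vartheta_x)+\tilde pg-\tilde gp .
\end{gathered}
\]
We first take $z=\lambda$ real. The formulas in (ii) cancel the terms of degrees one and two, for any choice of $\theta_2$.

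\emph{Degree three.} With $\xi_4=\xi_1-\xi_2+\xi_3$, we need
\begin{equation}\label{cubic}
(\Delta a+a(\xi_4)-a(z))p_3+(\xi_4-z)g_3=\mathcal N:=-b(\xi_4)q+\operatorname{Sym}\big[(\vartheta_2-a[\xi_3,z]\theta_2)(\xi_1,\xi_2)\,b(\xi_3)\big],
\end{equation}
where we symmetrize in $\xi_1,\xi_3$. Since $a[\xi,\xi,\lambda]+a[\xi,\lambda,\lambda]=a'[\xi,\lambda]$, we find
\[
\mathcal N(\xi,\xi,\lambda)=b(\lambda)\Big(-q(\xi,\xi,\lambda)+b(\xi)^2a'[\xi,\lambda]+\tfrac12(a'(\xi)-a'(\lambda))\theta_2(\xi,\xi)\Big).
\]
This vanishes if we set
\[
\theta_2(\xi_1,\xi_2)=2\,\frac{q(\xi,\xi,\lambda)-b(\xi)^2a'[\xi,\lambda]}{a'(\xi)-a'(\lambda)},\qquad \xi=\frac{\xi_1+\xi_2}2 .
\]
The quotient is smooth by the choice of $b$, and real by (H3). By symmetry, the restriction of $\mathcal N$ to $\xi_4=\lambda$ vanishes when $\eta\eta'=0$. By \eqref{factor}, $\mathcal N$ is then a combination of $\Delta a$ and $\xi_4-\lambda$ with tempered coefficients. This solves \eqref{cubic}.

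\emph{Degree four.} We claim that the quartic symbol of $\F_{11}$ vanishes on the diagonal $\xi_j=\xi$. There the contribution of $Q$ to $\partial_t\theta_2$ vanishes, because $q_0$ is real. The other terms add up to
\[
b(g_3+a[\xi,z]p_3)-b(\tilde g_3+a[\xi,z]\tilde p_3).
\]
By \eqref{cubic} and its counterpart for $\F_{12}$, both parentheses equal $\mathcal N/(\xi-z)$, again because $q_0$ is real. This proves the claim. Lemma~\ref{l:div} now provides $\theta_4,\vartheta_4$. They may be taken real, since $\F_{11}$ is imaginary.

\emph{Degree five.} Choose $c(\lambda)$ so that the quintic symbol of $\F_{21}$ agrees with $c(\lambda)\prod b(\xi_j)$ when all $\xi_j=\lambda$. The difference is a combination of $\xi_1-\xi_2+\xi_3-\xi_4+\xi_5-\lambda$ and of the differences $\xi_j-\xi_{j+1}$. The first part is removed by $g_5$, and the second is $O(\sn\su^3)=O(\sff)$. All terms of higher degree are $O(\sff)$.

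\emph{Complex $z$.} Extend all symbols by their Taylor polynomials in $i\kappa$, as we did for $a$. The identities of degree at most four then hold up to errors with a factor $\kappa^{M+1}$. Since $|\xi-z|\ge\kappa$, such errors can be divided by $\xi-z$, and remain small together with many derivatives.

We remove these errors in order. Define $g_1,\tilde g_1,\vartheta_2$ by (ii). Correct $g_3,\tilde g_3$ so that \eqref{cubic} and its counterpart hold. The diagonal cancellation above is valid for complex $z$, so Lemma~\ref{l:div} corrects $\theta_4,\vartheta_4$. If $M$ is large, all corrections are $O(\kappa^{M/2})$ in the admissible class, which gives (i).
\end{proof}

\section{The spectral problem}\label{s:spec}

In this section the time is fixed, and we study $\psi_x=U\psi$. We allow the potentials $p,\tilde p,\theta$ to be truncated to an interval $\mathcal J\subset\R$. All bounds are uniform in $t\geq T$ and in $\mathcal J$. Let
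\[
\spp=|u_b|+\su^2\lesssim\su,\qquad m_{\mathcal J}=\int_{\mathcal J}\su\,\M\su\,dx\lesssim1 .
\]

Throughout, $\chi\ge0$ is smooth and supported in the interior of $I$. We let $\tilde\chi$ be an extension supported in $\kappa\le1$, with $\bar\partial\tilde\chi=O(\kappa^{10})$, where $\bar\partial=\partial_{\bar z}$. Analyticity is replaced by Stokes' formula
\begin{equation}\label{stokes}
\int\chi f\,d\lambda=2i\iint\bar\partial(\tilde\chi f)\,d\lambda\,d\kappa .
\end{equation}
Applied on a strip $0<\kappa<\kappa_0$, it has the following consequence.
\begin{itemize}
\item[($*$)] Suppose $|f_k|\lesssim\kappa^{-1}$ and $|\bar\partial f_k|\lesssim1$ near the real axis. If $f_k\to f$ locally uniformly in $\kappa>0$, then the boundary values of $f_k$ converge to those of $f$ as distributions.
\end{itemize}

\subsection{The Riccati variables}
The quotient $w=\psi_2/\psi_1$ solves
\begin{equation}\label{ric}
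w_x=p+i(z+\theta)w-\tilde pw^2 .
\end{equation}
We have $\tilde p-\bar p=O(\kappa\su^3)$ and $\Im\theta=O(\kappa\su^2)$. Hence $s=|w|^2$ satisfies, for $s\le1$,
\begin{equation}\label{s-eq}
s_x=2(1-s)\Re(\bar pw)-2\kappa s(1+O(\su^2)).
\end{equation}

\begin{lemma}\label{l:ric}
Let $\kappa>0$. Then \eqref{ric} has a unique solution on $\R$ with $|w|\le1$. It satisfies
\begin{gather}
\frac{|w|}{1-s}\lesssim\frac{\M\spp}\kappa,\qquad |w(x)|\lesssim\int e^{-\kappa|x-y|}\spp(y)\,dy,\qquad|\bar\partial w|\lesssim\kappa^8\M\su,\label{w-pt}\\
\int\chi s\,d\lambda\lesssim\int e^{-\kappa|x-y|}(\su\,\M\su)(y)\,dy\qquad(\kappa\le1).\label{w-l2}
\end{gather}
If $d$ grows at most polynomially and $d_x=(i(z+\theta)-2\tilde pw)d+f$, then
\begin{equation}\label{contr}
\frac{|d|}{1-s}(x)\le\int_{-\infty}^xe^{-\kappa(x-y)/2}\frac{|f|}{1-s}\,dy .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{s-eq}, the flow maps the closed unit disc into itself, and eventually into a compact subset of the open disc. The same identity gives
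\[
\partial_x\frac{|d|}{1-s}\le-\frac\kappa2\frac{|d|}{1-s}+\frac{|f|}{1-s}.
\]
This proves \eqref{contr}, and shows that the flow contracts the hyperbolic metric. Existence, uniqueness and differentiability in parameters follow.

Next,
\[
\partial_x\operatorname{artanh}|w|\le C\spp-\frac\kappa2\frac{|w|}{1-s}.
\]
Integrate this from the last point to the left of $x$ where $|w|/(1-s)\le2C\M\spp(x)/\kappa$. This gives the first bound in \eqref{w-pt}. The second follows from $w_x-izw=O(\spp)$. The third is \eqref{contr} with $f=O(\kappa^{10}\su^2)$.

Finally, \eqref{stokes} applied above height $\kappa$ gives $|\int\chi w\,d\lambda|\lesssim\M\su$. So by \eqref{s-eq}, the function $\Lambda=-\int\chi\ln(1-s)\,d\lambda$ satisfies $\Lambda_x+\kappa\Lambda\le C\su\,\M\su$. This proves \eqref{w-l2}.
\end{proof}

Write $w_-=w$. The quotient $\psi_1/\psi_2$, solved from the right, gives a function $w_+$ with the same bounds. The Jost solutions are
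\[
\psi^-=e^{-izx/2+\Phi_-}\binom1{w_-},\qquad\psi^+=e^{izx/2+\Phi_+}\binom{w_+}1,
\]
where
\[
\Phi_-=\int_{-\infty}^x\Big(\tilde pw_--\frac i2\theta\Big)dy,\qquad\Phi_+=-\int_x^\infty\Big(pw_++\frac i2\theta\Big)dy .
\]
By \eqref{s-eq} we have $\partial_x(\Re\Phi_-+\frac12\ln(1-s))\ge-C\kappa\su^2$. Together with \eqref{w-pt}, and arguing symmetrically for $\Phi_+$, this gives
\begin{equation}\label{Phi}
\Re\Phi_\pm\ge-C,\qquad|\Phi_\pm|\lesssim m_{\mathcal J}/\kappa,\qquad|\bar\partial\Phi_\pm|\lesssim m_{\mathcal J}\kappa^8 .
\end{equation}
We set
\[
\fa=\det(\psi^-,\psi^+)=e^{\Phi_-+\Phi_+}(1-w_-w_+)=e^{\Phi_-(+\infty)},\qquad\Psi=\fa^{-1}(\psi^-,\psi^+).
\]

\subsection{The real axis}
For bounded $\mathcal J$ these functions extend continuously to real $z$. There $U\in su(1,1)$, so $\psi^*=\sigma_1\bar\psi$ is a solution whenever $\psi$ is. Hence
\[
\psi^-=\fa\,\psi^{+*}+\fb\,\psi^+,\qquad|\fa|^2-|\fb|^2=1 .
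\]
With $\Psi^*=\sigma_1\bar\Psi\sigma_1$, this gives the jump relation
\begin{equation}\label{jump}
\Psi^*=\frac1{\bar\fa}\,\Psi\begin{pmatrix}1&\bar\fb\\-\fb&1\end{pmatrix}.
\end{equation}
A superscript $L$ indicates that $\mathcal J=[-L,L]$.

\begin{lemma}\label{l:real}
Let $\mathcal J$ be bounded, and $h=\chi\ln|\fa|\ge0$.

a) For $\ell>0$ and $\lambda_0\in\R$ we have $\int_{|\lambda-\lambda_0|<\ell}\chi|\Psi(x,\lambda)|^2d\lambda\lesssim\ell+\M\spp(x)$.

b) We have $\chi\arg\fa=\Hh h+k$, with $\|h\|_{L^1}+\|k\|_{H^2}\lesssim m_{\mathcal J}$.

c) As $L\to\infty$, the pair $(\fa^L,\fb^L)$ converges in measure to a limit $(\fa(t),\fb(t))$, and $h^L$ converges in $L^1$. Moreover
\begin{equation}\label{trace}
\lim_{t\to\infty}\int\chi\big(\ln|\fa(t)|-\pi|\hat u_b(t)|^2\big)d\lambda=0 .
\end{equation}
\end{lemma}

\begin{proof}
a) Let $G=(1+w_-w_+)/(1-w_-w_+)$. On the real axis $e^{-2\Re\Phi_\pm}=1-|w_\pm|^2$, so the Hilbert--Schmidt norm of $\Psi$ is given by $|\Psi|^2=2\Re G$. By \eqref{w-pt} we have $|G|\lesssim1+\M\spp/\kappa$ and $|\bar\partial G|\lesssim1$. We may assume that $\ell$ is small. Apply \eqref{stokes} to a bump function at scale $\ell$, extended to height $\ell$ with $\bar\partial\tilde\chi=O(\kappa\ell^{-2})$.

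b) By \eqref{Phi}, $\bar\partial(\tilde\chi\ln\fa)=O(m_{\mathcal J}\kappa^7)$. The bound for $h$ follows from \eqref{stokes}. The Cauchy transform of $\bar\partial(\tilde\chi\ln\fa)$, restricted to $\R$, is $O(m_{\mathcal J})$ in $H^2$. Subtracting it from $\tilde\chi\ln\fa$ leaves a function in the Hardy space of the upper half-plane. This gives the bound for $k$.

c) For $L<L'$, the transfer matrices $\mathsf T=\left(\begin{smallmatrix}\fa&\bar\fb\\\fb&\bar\fa\end{smallmatrix}\right)$ satisfy $\mathsf T^{L'}=\mathsf T_+\mathsf T^L\mathsf T_-$, where $\mathsf T_\pm$ correspond to the two added intervals. By b) and the weak type $(1,1)$ bound for $\Hh$, the matrices $\mathsf T_\pm$ tend to the identity in measure as $L\to\infty$, uniformly in $L'$. Also $\mathsf T^L$ is bounded in measure. Hence $\mathsf T^L$ is Cauchy in measure.

The inequality $|\fa^{L'}|\le4|\fa_+\fa^L\fa_-|$ and b) show that the functions $h^{L'}$ are uniformly integrable. So they converge in $L^1$.

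Finally, for fixed $\kappa>0$, iterating \eqref{ric} once gives
\[
\ln\fa^L=\int\frac{|\widehat{1_{\mathcal J}u_b}(\xi)|^2}{i(\xi-z)}\,d\xi-\frac i2\int_{\mathcal J}\theta_2\,dx+O_\kappa(\|\su(t)\|_{L^\infty}).
\]
Apply $(*)$ to the remainder and take real parts to obtain \eqref{trace}.
\end{proof}

\section{Decay below the Strichartz exponent}\label{s:mor}

Here $\mathcal J=\R$, $w=w_-$ and $\Phi=\Phi_-$. Theorem~\ref{t:str} will follow from an interaction Morawetz bound for $w$.

\begin{proposition}\label{p:mor}
There is $\beta>0$ such that, for $0<\kappa\le1$,
\[
\int_T^\infty\!\!\iint\chi(\lambda)\big(\kappa|u_b|^2s^2+\kappa^3s^3\big)\,d\lambda\,dx\,dt\lesssim\kappa^{\beta-2}.
\]
\end{proposition}

The $L^6$ bound alone would give this with $\beta=0$. The proof occupies Subsections~\ref{ss:prel}--\ref{ss:err}.

For fixed $\lambda$ we pass to the frame moving with velocity $a'(\lambda)$, and multiply $u$ by $e^{-i(\lambda x-a(\lambda)t)}$. This replaces $V$ by $V+a'(\lambda)U$, up to a constant matrix, and preserves the formulas in Proposition~\ref{p:lax}(ii). So we may write our identities as if $\lambda=a(0)=a'(0)=0$. We also write them for $a''(0)=2$. In general all fluxes carry the smooth positive factor $a''(\lambda)/2$.

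\subsection{Preliminary bounds}\label{ss:prel}
Let $\A=(\M\su^5)^{1/5}$ and $\omega=\A/\kappa$. Then $\M\su\le\A\lesssim1$ and $\A\in L^6_{t,x}$. By the Coifman--Rochberg theorem \cite{CR}, $\M(\A^j)\lesssim\A^j$ for $1\le j\le4$.

Let $R=(\partial_x+\kappa)^{-1}$, $w_1=Ru_b$ and $\mathsf r=|w-w_1|+\omega s$. We use Lemma~\ref{l:ric}, Plancherel's theorem in $\lambda$, and the identity $w-w_1=R(p_3+i\theta w-\tilde pw^2)$. They give
\begin{equation}\label{basic}
\begin{gathered}
|w|+|w_1|\lesssim\omega,\qquad(1-s)^{-1}\lesssim1+\omega,\\
\int\chi(s+|w_1|^2)\,d\lambda\lesssim\kappa\omega^2,\qquad\int\chi\,\mathsf r\,d\lambda\lesssim\kappa\omega^3,\qquad\int\chi\|w\|_{L^2_x}^2d\lambda\lesssim\kappa^{-1}.
\end{gathered}
\end{equation}

We also need to know that $w$ is small unless $\lambda$ is close to the local frequency of $u$. Set
\[
\se=\kappa\su+K*|(D-\lambda)u^{[n-2]}|\lesssim\su .
\]
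We claim that there is $\sn_\kappa$, independent of $\lambda$, with
\begin{equation}\label{null}
\se\,(|w|+|w_1|)\lesssim(1+\omega)\A^2+\kappa^{-1}\sn_\kappa,\qquad\|\sn_\kappa\|_{L^2_{t,x}}\lesssim1 .
\end{equation}
Indeed, $w=R(u_b-\bar u_bw^2)+O(\A^2/\kappa)$, and $R$ has a real kernel. So it suffices to estimate $f_xR(\bar u_b\varphi)$, where $f$ is a translate of $u^{[n-2]}$ and $\varphi\in\{1,w^2\}$. We have
\[
f_xR(\bar u_b\varphi)=-fR(\varphi\,\partial_x\bar u_b)+O\Big(\int_0^\infty e^{-\kappa y}\big|\partial_x(f\,\bar u_b(\cdot-y))\big|\,dy\Big).
\]
Since $|\varphi_x|\lesssim\kappa+\su$, integration by parts gives $R(\varphi\,\partial_x\bar u_b)=O((1+\omega)\A)$. The last term, averaged over the translates $f$, defines $\kappa^{-1}\sn_\kappa$. It is controlled by \eqref{disp}.

\subsection{The interaction functional}\label{ss:int}
The time evolution of $w$ and $\Phi$ has the form
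\begin{equation}\label{time}
w_t=g-i(a(z)+\vartheta)w-\tilde gw^2+d,\qquad\Phi_t=\tilde gw+\tfrac i2\vartheta+\varepsilon .
\end{equation}
To describe the defects $d,\varepsilon$, let $\psi=e^{ita(z)/2}\psi^-$ and $\varrho=(\partial_t-V)\psi$. Then
\begin{equation}\label{var}
\varrho_x=U\varrho+\F\psi,\qquad\varepsilon=\varrho_1/\psi_1,\qquad d=\det(\psi,\varrho)/\psi_1^2 .
\end{equation}
Thus $d$ satisfies \eqref{contr} with $f=O(|\F|)$. Pairing $\varrho$ with the solution which equals $(0,1)^T$ at $x$, we get
\[
\varepsilon(x)=\int_{-\infty}^x\frac{\F_{11}(1+ww^x_+)+\F_{12}w-\F_{21}w^x_+}{1-ww_+^x}\,dy ,
\]
where $w_+^x$ is $w_+$ for the interval $(-\infty,x)$.

By \eqref{w-pt}, the last integrand is $O(\omega\su^5+(1+\omega)\sff)$. Also $\int e^{-\kappa|x-y|/2}\su(x)\,dx\lesssim\min(\omega(y),\kappa^{-1/2})$. Hence
\begin{equation}\label{defect}
\|\varepsilon\|_{L^\infty}\lesssim\kappa^{-1}\int(\A^6+\sff)\,dx,\qquad\int\frac{\su|d|}{1-s}\,dx\lesssim\kappa^{-3/2}\int(\A^6+\sff)\,dx .
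\end{equation}

Set $\Phi_1=\Re\Phi+\frac12\ln(1-s)$ and $\Phi_2=\Im\Phi$. From \eqref{ric} and \eqref{time},
\[
\partial_x\Phi_1=\rho,\qquad\partial_x\Phi_2=\varpi,\qquad\partial_t\Phi_1=j+\Re\varepsilon-\frac{\Re(\bar wd)}{1-s},\qquad\partial_t\Phi_2=S+\Im\varepsilon,
\]
where the densities and fluxes are
\begin{equation}\label{dens}
\begin{aligned}
\rho&=\frac{\kappa s+\Re((\tilde p-\bar p)w)+\frac12(1+s)\Im\theta}{1-s},&\varpi&=\Im(\tilde pw)-\tfrac12\Re\theta,\\
j&=\frac{-s\Im a(z)+\Re((\tilde g-\bar g)w)-\frac12(1+s)\Im\vartheta}{1-s},\qquad&S&=\Im(\tilde gw)+\tfrac12\Re\vartheta .
\end{aligned}
\end{equation}
Since $\rho\ge-C\su^2$ and $\int\rho\,dx=\Re\Phi(+\infty)$, we have $\|\rho\|_{L^1}+\|\varpi\|_{L^1}\lesssim1+\|w\|_{L^2}$.

Our functional is $\mathcal I=\int\Phi_2\,\rho\,dx$. By \eqref{basic}, $\int\chi|\mathcal I|\,d\lambda\lesssim\kappa^{-1}$. Differentiating in time and integrating by parts gives
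\[
\Big|\frac{d\mathcal I}{dt}-\int J\,dx\Big|\lesssim(1+\|w\|_{L^2})\|\varepsilon\|_{L^\infty}+\int\frac{\su|d|}{1-s}\,dx,\qquad J=\rho S-j\varpi .
\]
By \eqref{basic} and \eqref{defect} we conclude that, uniformly in $T'$,
\begin{equation}\label{J-bd}
\Big|\int_T^{T'}\!\!\iint\chi J\,d\lambda\,dx\,dt\Big|\lesssim\kappa^{-3/2}.
\end{equation}

\subsection{The positive term}\label{ss:pos}
Let $\sL_m$ denote a sum of admissible forms of degree at least $m$. For $m=1,2$, let $\sE_m$ denote a form of degree $m$ whose symbol vanishes at $\xi=\kappa=0$. Then $|\sE_m|\lesssim\se\,\su^{m-1}$. By Proposition~\ref{p:lax},
\begin{equation}\label{taylor}
\begin{gathered}
g_1=i(\partial_x-\kappa)u_b+\partial_x\sE_1+\kappa\sE_1,\qquad\tilde g_1=-i(\partial_x+\kappa)\bar u_b+\partial_x\sE_1+\kappa\sE_1,\\
\vartheta_2=2|u_b|^2+\sE_2,\qquad a(z)=-\kappa^2+O(\kappa^3),\\
\tilde g-\bar g=\kappa(-2i\bar u_b+\sE_1+\sL_3),\qquad\tilde p-\bar p=\kappa\sL_3,\qquad\Im\theta,\ \Im\vartheta=\kappa\sL_2 .
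\end{gathered}
\end{equation}

Write $w^l$ for any monomial of degree $l$ in $w,\bar w$. By an \emph{error term} we mean an expression
\[
\kappa^k(1-s)^{-k'}\,\mathsf m\,w^l,\qquad k\ge1,\quad0\le k'\le k,
\]
where $\mathsf m$ is an admissible form of degree $m$, the total degree $l+m\ge4$ is even, and one of the following holds:
\[
\text{(A)}\quad k+m=3\ \text{ and }\ \mathsf m=\sE_m,\qquad\qquad\text{(B)}\quad k+m\ge4 .
\]

\begin{lemma}\label{l:pos}
Let $X+iY=\bar u_bw$ and $\rho_0=\kappa s/(1-s)$. Modulo $x$ derivatives we have $J=J^++E$, where $E$ is a finite sum of error terms and
\[
J^+=\frac\kappa{1-s}\Big[(4-s)(X-\rho_0)^2+s(Y^2+\rho_0^2)\Big]\gtrsim\kappa|u_b|^2s^2+\kappa^3s^3 .
\]
\end{lemma}

\begin{proof}
Insert \eqref{taylor} into \eqref{dens}. The leading parts are
\[
\rho_0,\qquad\varpi_0=Y,\qquad j_0=\frac{2\kappa Y}{1-s},\qquad S_0=|u_b|^2-\Re\big(w(\partial_x+\kappa)\bar u_b\big).
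\]
Omitting polynomial factors in $w,\bar w$, the remainders in $\rho,\varpi,j,S$ are respectively
\[
\frac{\kappa\sL_2}{1-s},\qquad\sL_2,\qquad\frac{\kappa(\sE_1w+O(\kappa^2)s+\sL_2)}{1-s},\qquad(\partial_x\sE_1+\kappa\sE_1)w+\sE_2+\sL_3w+\sL_4 .
\]
With the same convention,
\begin{equation}\label{wx}
w_x=u_b-\kappa w-\bar u_bw^2+\sL_2w+\sL_3,\qquad\frac{s_x}{2(1-s)}=X-\rho_0+\sL_3w+\frac{\kappa\sL_2}{1-s}.
\end{equation}
Every product in $J$ which contains a remainder is an error term, except for $\rho_0w\,\partial_x\sE_1$. This one becomes a sum of error terms after we integrate by parts and use \eqref{wx}.

It remains to consider $J_0=\rho_0S_0-j_0Y$. Here the remainders in \eqref{wx} again contribute only error terms, so we omit them. Then $S_0=2|u_b|^2-X_x-2\kappa X-X^2+Y^2$. Since $s|u_b|^2=X^2+Y^2$,
\[
J_0=\frac\kappa{1-s}\big[(2-s)X^2+sY^2-2\kappa sX\big]-\rho_0X_x .
\]
Integrate the last term by parts, using $\partial_x\rho_0=2\kappa(X-\rho_0)/(1-s)$. We obtain
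\[
\frac\kappa{1-s}\big[(4-s)X^2+sY^2-2(2-s)\rho_0X\big]=J^++\frac{4\kappa\rho_0(X-\rho_0)}{1-s}=J^++\partial_x\rho_0^2 .
\]
The lower bound follows from $J^+\gtrsim\kappa s(X^2+Y^2+\rho_0^2)$.
\end{proof}

\subsection{The error terms}\label{ss:err}
Let $E_4$ be the quartic part of $E$. It is obtained by keeping the terms with $l+m=4$, replacing $w$ by $w_1$, and dropping the factors $(1-s)^{-k'}$. We estimate $E-E_4$ in two ways, and then treat $E_4$.

\emph{Large amplitudes.} If $\omega\ge1$ then $\kappa/(1-s)\lesssim\A$. Terms of type (A) and their quartic parts are then $O(\A^3(s+|w_1|^2))$. Terms of type (B) and their quartic parts are $O(\A^4)$. By \eqref{basic},
\[
\int\chi|E-E_4|\,d\lambda\lesssim\kappa^{-2}\omega^{-1}\A^6 .
\]

\emph{Moderate amplitudes.} For any $\omega$, the bounds $|w|,|w_1|\lesssim\omega$ give
\[
|E-E_4|\lesssim(1+\omega)^C\big[\kappa\A\,\se\,(|w|+|w_1|)\,\mathsf r+\kappa\A^3\mathsf r+\kappa^{-1}\A^6\big].
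\]
The first term accounts for type (A). The second accounts for type (B) when $k+m=4$ or $l+m=4$, and the third for the rest of type (B). By \eqref{basic} and \eqref{null},
\[
\int\chi|E-E_4|\,d\lambda\lesssim\kappa^{-1}(1+\omega)^C(\A^6+\sn_\kappa^2).
\]
Use the first estimate where $\omega>\kappa^{-\beta}$ and the second elsewhere. For small $\beta$, the space-time integral is $O(\kappa^{\beta-2})$.

\emph{The quartic part.} We have $\int E_4\,dx=\int(J_4-J_4^+)\,dx$. Here $J_4^+=\kappa(\partial_x|w_1|^2)^2$, so its integral has symbol $\kappa\eta^2\mathbf b/\Pi$, where
\[
\mathbf b=\prod_jb(\xi_j),\qquad\Pi=(\kappa+i\xi_1)(\kappa-i\xi_2)(\kappa+i\xi_3)(\kappa-i\xi_4).
\]
The quadratic parts of the densities are $\rho_2=\kappa(|w_1|^2+\sL_2)$ and $\varpi_2=\Im(\bar u_bw_1)+\sL_2$. The curvature has no terms of degree less than four, so $j_2,S_2$ are their exact fluxes for the linear flow. At the symbol level,
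\[
j_2=-a[\xi_1,\xi_2]\rho_2(\xi_1,\xi_2),\qquad S_2=-a[\xi_3,\xi_4]\varpi_2(\xi_3,\xi_4).
\]
By \eqref{factor}, the symbol of $\int J_4\,dx$ is therefore
\[
\eta a_2\rho_2\varpi_2=\frac{\kappa\eta}\Pi\big(-(\xi_3+\xi_4)\mathbf b+G\big),
\]
where $G$ is admissible and vanishes to second order at $\xi=\kappa=0$.

Symmetrize under $(\xi_1,\xi_2)\leftrightarrow(\xi_3,\xi_4)$. The first term becomes $\kappa\eta^2\mathbf b/\Pi$, and cancels $J_4^+$. The second becomes $\kappa\eta(\eta G_1+\eta'G_2)/\Pi$, where $G_1,G_2$ vanish at $\xi=\kappa=0$. Hence $G_1,G_2$ are combinations of $\kappa$ and of the four factors of $\Pi$.

Undoing the Galilean shift, the symbol of $\int E_4\,dx$ is a sum of terms
\[
\kappa^{k-2}\,\eta\eta''\,m(\xi,z)\prod_{k\text{ factors}}\frac1{\kappa\pm i(\xi_j-\lambda)},\qquad k\in\{3,4\},\quad\eta''\in\{\eta,\eta'\},
\]
with $m$ admissible. Write each factor as $\int_0^\infty e^{-\kappa y_j\mp i(\xi_j-\lambda)y_j}dy_j$. Integration against $\chi\,d\lambda$ gains a factor $\la\sum\pm y_j\ra^{-2}$. What remains is a superposition of forms as in Lemma~\ref{l:div}(b), with total weight $O(\kappa^{k-2}\kappa^{1-k})$. So the contribution of $E_4$ is $O(\kappa^{-1})$.

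Together with \eqref{J-bd} and Lemma~\ref{l:pos}, these bounds prove Proposition~\ref{p:mor}.\qed

\subsection{Proof of Theorem~\ref{t:str}}
Choose $I$ and $\chi$ so that $\chi=1$ near $\operatorname{supp}P$, and let $f=P(D)u$. It suffices to bound the measure of $\{t\ge T,\ |f|\ge A\}$ by a power of $A$ better than $A^{-6}$, for small $A$. Let $\kappa=A^{1/2}$, $K_\kappa=\kappa K(\kappa\,\cdot)$ and
\[
B=\big|\partial_x|f|^2\big|+\int K_\kappa(y)\big|\partial_x(f(x-y)\bar f(x))\big|\,dy,\qquad\|B\|_{L^2_{t,x}}\lesssim1 .
\]
Fix a small $c>0$. Outside a set of measure $O(A^{-27/5})$ we have
\[
\M f\le A^{9/10},\qquad B\le cA^{13/5},\qquad\M(\su^2)\le cA .
\]

Consider such a point with $|f(x)|\ge A$, and let $\xi=\Im(f_x/f)(x)$. The identity
\[
\bar f(x)(f_x-i\xi f)(x-y)=\partial_x\big(f(x-y)\bar f(x)\big)-\frac{\partial_x|f(x)|^2}{2f(x)}f(x-y)
\]
gives $K_\kappa*|f_x-i\xi f|(x)\lesssim c\kappa A$. Let $P_\xi$ be a smooth projector to frequencies within $\kappa$ of $\xi$. Then $|P_\xi f(x)|\ge A/2$. In particular $\xi$ is within $\kappa$ of $\operatorname{supp}P$.

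For $|\lambda-\xi|\le\kappa$, substitute $u_b=(\partial_x-iz)w+\bar u_bw^2+O(\su^2)$ into $P_\xi f=P_\xi(P/b)(D)u_b$. This gives $A\lesssim K_\kappa*(\kappa|w|+|u_b|s)(x)$. Averaging over these $\lambda$,
\[
\kappa\lesssim\int\chi\,K_\kappa*\big(A^{-6}\kappa^6s^3+A^{-2}|u_b|^2s^2\big)\,d\lambda .
\]
By Proposition~\ref{p:mor}, the set of such points has measure $O(A^{-6}\kappa^\beta+A^{-2}\kappa^{\beta-4})=O(A^{\beta/2-6})$.\qed

\section{Convergence of the scattering data}\label{s:data}

We now take $z=\lambda$ real. The aim of this section is the following result.

\begin{proposition}\label{p:data}
As $t\to\infty$, the pair $(\fa(t),e^{ita(\lambda)}\fb(t))$ converges in measure on $I$ to a finite limit $(\fa_\infty,\fb_\infty)$. Moreover $\chi\ln|\fa(t)|\to\chi\ln|\fa_\infty|$ in $L^1$.
\end{proposition}

The second assertion rules out concentration of mass on a null set of velocities.

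\subsection{The evolution of the data}
Truncate the potentials in both $U$ and $V$ to $[-L,L]$. The curvature becomes $1_{[-L,L]}\F$, plus point masses of size $\su(t,\pm L)$ at $\pm L$. Define
\[
\sS=(\sS_1,\sS_2,\sS_3)=\fa^{-1}\big(1,\ e^{ita(\lambda)}\fb,\ e^{-ita(\lambda)}\bar\fb\big),\qquad|\sS_j|\le1 .
\]
The function $\varrho$ in \eqref{var} vanishes for $x<-L$. For $x>L$,
\[
e^{-ita/2}\varrho=\big(\fa_te^{-i\lambda x/2},\ (\fb_t+ia\fb)e^{i\lambda x/2}\big)^T.
\]
Integrating $\partial_x\det(\varrho,\psi^\pm)$ gives $\partial_t\sS_1$ and $\partial_t\sS_2$. Starting from $\psi^+$ instead gives $\partial_t\sS_3$. Since $\bar\fa/\fa=\sS_1^2+\sS_2\sS_3$, we obtain
\begin{equation}\label{Sdot}
|\partial_t\sS^L|+|\partial_t\arg\fa^L|\lesssim\sum_{i,j}\Big|\int_{-L}^L\det(\F\Psi_i,\Psi_j)\,dx\Big|+\sum_\pm(\su|\Psi|^2)(t,\pm L),
\end{equation}
where $\Psi_1,\Psi_2$ are the columns of $\Psi$.

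\begin{lemma}\label{l:quintic}
There is $H\in L^1(T,\infty)$, independent of $L$, such that
\[
\int\chi\big(|\partial_t\sS^L|+|\partial_t\arg\fa^L|\big)d\lambda\lesssim H(t)+\su(t,L)+\su(t,-L).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:real}(a), $\int\chi|\Psi|^2d\lambda\lesssim1$. This handles the boundary terms and the $O(\sff)$ part of $\F$. It remains to bound
\[
\int\chi\Big|\int_{-L}^L|u_b|^4u_b\,Z\,dx\Big|\,d\lambda,\qquad Z=\Psi_{1i}\Psi_{1j},
\]
and a symmetric term involving the second row of $\Psi$.

Let $\mathcal R=\M(|u_b|^2+\su^4)$, so that $|u_b|^2+(\M\spp)^2\lesssim\mathcal R\lesssim1$. By Theorem~\ref{t:str}, $\mathcal R\in L^{3-\delta/2}_{t,x}$. The inequality $|\partial_x\M f|\le\M f_x$ (see \cite{Kin}) gives
\[
\mathsf d:=|\partial_x\mathcal R|+\big|\partial_x|u_b|^2\big|\in L^2_{t,x}.
\]
Take a dyadic partition of unity $1=\sum_\kappa\varphi(\mathcal R/\kappa^2)$. For each $\kappa$, take a smooth partition $1=\sum\varphi_Q(x)$ adapted to intervals $Q$ of length $1/\kappa$. Set
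\[
f_Q=\varphi_Q\,\varphi(\mathcal R/\kappa^2)|u_b|^4u_b,\qquad E_Q=Q\cap\{\varphi(\mathcal R/\kappa^2)\ne0\}.
\]
We call $Q$ active at time $t$ if $E_Q$ is nonempty.

\emph{Step 1: a single interval.} Pick $x_Q\in E_Q$. Then $\M\spp(x_Q)\lesssim\kappa$, so $\int_Q\spp\,dx\lesssim1$. By Gronwall's inequality, $|\Psi|\approx|\Psi(x_Q)|$ on $Q$. Since $\partial_x(e^{i\lambda x}Z)=O(\spp|\Psi|^2)$, the function $e^{i\lambda x}Z$ has size and total variation $O(|\Psi(x_Q)|^2)$ on $Q$. Therefore
\[
\Big|\int_{-L}^Lf_QZ\,dx\Big|\lesssim|\Psi(x_Q,\lambda)|^2\sup_{Q'\subset Q}\Big|\int_{Q'}f_Qe^{-i\lambda x}dx\Big|\lesssim|\Psi(x_Q,\lambda)|^2\int\frac{|\hat f_Q(\xi)|}{\kappa+|\lambda-\xi|}\,d\xi ,
\]
where the supremum is over subintervals. Lemma~\ref{l:real}(a), applied on dyadic scales $\ell\ge\kappa$, bounds the integral of this against $\chi\,d\lambda$ by $\ln(2+1/\kappa)\|\hat f_Q\|_{L^1}$.

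\emph{Step 2: the Fourier norm.} For every real $\xi$,
\[
\|\hat f_Q\|_{L^1}^2\lesssim\|f_Q\|_{L^2}\|(D-\xi)f_Q\|_{L^2}.
\]
Choose $\xi$ to minimize $\|(D-\xi)u_b\|_{L^2(E_Q)}$. Expanding the square gives
\[
\|u_b\|^2_{L^2(E_Q)}\|(D-\xi)u_b\|^2_{L^2(E_Q)}\le\iint_{Q\times Q}|u_b'(x)\bar u_b(y)+u_b(x)\bar u_b'(y)|^2dx\,dy=:\kappa^{-1}B_Q^2 .
\]
Since $|u_b|\lesssim\kappa$ on $E_Q$, we have
\[
\|f_Q\|_{L^2}\lesssim\kappa^4\|u_b\|_{L^2(E_Q)}\lesssim\kappa^{9/2},\qquad\|(D-\xi)f_Q\|_{L^2}\lesssim\kappa^{11/2}+\kappa^3\|\mathsf d\|_{L^2(Q)}+\kappa^4\|(D-\xi)u_b\|_{L^2(E_Q)}.
\]
Hence
\[
\|\hat f_Q\|_{L^1}\lesssim\kappa^5+\kappa^{15/4}\big(B_Q+\|\mathsf d\|_{L^2(Q)}\big)^{1/2}.
\]
By \eqref{disp}, $\int\sum_Q(B_Q^2+\|\mathsf d\|^2_{L^2(Q)})\,dt\lesssim1$, uniformly in $\kappa$.

\emph{Step 3: summation.} Let $\mathcal R_\kappa=\min(\mathcal R,\kappa^2)$. If $Q$ is active, then
\[
\kappa^5\lesssim\kappa^{-1}\sup_Q\mathcal R_\kappa^3\lesssim\int_Q\big(\mathcal R_\kappa^3+\mathcal R_\kappa^{3/2}\mathsf d\big)dx .
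\]
Since $\iint\mathcal R_\kappa^3\,dx\,dt\lesssim\kappa^\delta$, it follows that $\int\sum_{Q\text{ active}}\kappa^5\,dt\lesssim\kappa^{\delta/2}$. H\"older's inequality now gives
\[
\int\sum_Q\|\hat f_Q\|_{L^1}\,dt\lesssim\kappa^{3\delta/8}.
\]
This is summable against $\ln(2+1/\kappa)$ over dyadic $\kappa\lesssim1$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:data}}
On a bounded time interval, the integral of $\su(t,\pm L)$ tends to zero as $L\to\infty$. By Lemmas~\ref{l:real}(c) and~\ref{l:quintic}, $\chi\sS(t)$ is therefore Cauchy in $L^1$ as $t\to\infty$. The functions $h(t)=\chi\ln|\fa(t)|$ are bounded in $L^1$, so the limit of $\sS_1$ is nonzero almost everywhere. This proves the first assertion.

Let $t_n\to\infty$. Passing to a subsequence, $h(t_n)$ converges weakly to a measure $\mu$. By Lemma~\ref{l:real}(b),
\[
\Hh(h^L(t_n)-h^L(t_m))=\chi\big(\arg\fa^L(t_n)-\arg\fa^L(t_m)\big)-k^L(t_n)+k^L(t_m).
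\]
The functions $k^L(t_n)$ are bounded in $H^2$. After passing to subsequences, they converge locally uniformly, first as $L\to\infty$ and then as $n\to\infty$. By Lemma~\ref{l:quintic}, the distributions $\Hh(h(t_n)-h(t_1))$ are therefore measures, and converge in total variation on compact sets.

In particular, both $\mu-h(t_1)$ and its Hilbert transform are measures. By the F.~and M.~Riesz theorem \cite[Ch.~II]{Gar}, both are absolutely continuous. The same argument applies to $h(t_n)-\mu$.

It follows that $\Hh(h(t_n)-\mu)\to0$ in $L^1+L^2$, where away from $\operatorname{supp}\chi$ we use the weak convergence. The weak type bound for $\Hh$ then gives $h(t_n)\to\mu$ in measure. These functions are nonnegative, and their integrals converge to that of $\mu$. By Scheff\'e's lemma they converge in $L^1$.\qed

\section{Wave packet testing}\label{s:wp}

Set $\nu=\pi^{-1}\ln|\fa_\infty|$, and define $W(v)^2=\nu(\xi_v)/q_0(\xi_v)$. By \eqref{trace} and Proposition~\ref{p:data}, in the interior of $I$ we have
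\begin{equation}\label{mass}
|\hat u(t,\xi)|^2d\xi\rightharpoonup\frac\nu{b^2}\,d\xi=W(a'(\xi))^2a''(\xi)\,d\xi .
\end{equation}
So $W$ does not depend on $I$, and is defined on all of $\V$. The $H^N$ bound prevents the escape of mass to high frequency. Hence $\|u(t)\|_{L^2}\to\|W\|_{L^2}$.

\subsection{The limiting problem}
Rescaling along a ray will lead to the following situation.

\begin{lemma}\label{l:rigid}
Let $P\in L^2_{loc}(\R)$ and $|\fa_0|^2-|\fb_0|^2=1$. Let $\Psi(y,\zeta)$ be holomorphic in $\Im\zeta>0$, with
\[
\Psi_y=\begin{pmatrix}-i\zeta/2&\bar P\\P&i\zeta/2\end{pmatrix}\Psi,\qquad\det\Psi=1/\fa_0 .
\]
For each $y$, assume that $\mathbf m=\Psi e^{i\zeta y\sigma_3/2}$ is $O(1+1/\Im\zeta)$, and that its off-diagonal entries tend to zero as $\zeta\to i\infty$. Assume also that the distributional boundary values of $\Psi$ satisfy \eqref{jump} with $\fa=\fa_0$ and $\fb=\fb_0e^{-i\zeta^2/2}$. Then
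\[
P=\alpha e^{iy^2/2},\qquad\text{with $\alpha$ constant and}\quad|\alpha|^2=\nu_0:=\pi^{-1}\ln|\fa_0| .
\]
\end{lemma}

\begin{proof}
We first exhibit one such pair, with potential $P^0=\sqrt{\nu_0}\,e^{iy^2/2}$. The substitution $\psi=e^{-iy^2\sigma_3/4}f(\varsigma)$, $\varsigma=y-\zeta$, leads to Weber's equation
\[
f'=\big(\tfrac i2\varsigma\sigma_3+\sqrt{\nu_0}\,\sigma_1\big)f .
\]
It has entire solutions with the standard asymptotics \cite[Ch.~6]{Olv}
\[
f^-=(-\varsigma)^{-i\nu_0}e^{i\varsigma^2/4}\big(e_1+O(\varsigma^{-1})\big),\qquad f^+=\varsigma^{i\nu_0}e^{-i\varsigma^2/4}\big(e_2+O(\varsigma^{-1})\big).
\]
These hold in closed subsectors of $|\arg(-\varsigma)-\frac\pi4|<\frac{3\pi}4$ and $|\arg\varsigma+\frac\pi4|<\frac{3\pi}4$ respectively.

Evaluating on the negative imaginary axis gives $\det(f^-,f^+)=e^{\pi\nu_0}$. Hence $f^-=e^{\pi\nu_0}f^{+*}+\fb'f^+$, with $|\fb'|=|\fb_0|$. This relation and the asymptotics show that $e^{\pm i\varsigma^2/4}f^\pm$ are bounded in the closed lower half-plane. Set
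\[
\psi^\pm=c_\pm e^{\pm i\zeta^2/4}e^{-iy^2\sigma_3/4}f^\pm .
\]
We can choose the unimodular constants $c_\pm$ so that $\psi^-=\fa_0\psi^{+*}+\fb_0e^{-i\zeta^2/2}\psi^+$. Then $\Psi^0=\fa_0^{-1}(\psi^-,\psi^+)$ satisfies all the hypotheses. It is entire, and $\mathbf m^0$ is bounded for $\Im\zeta\ge0$.

Now let $\mathbf D=\Psi(\Psi^0)^{-1}=\mathbf m(\mathbf m^0)^{-1}$. On the real axis $\mathbf D^*=\mathbf D$. By reflection, $\mathbf D$ extends to an entire function of size $O(1+1/|\Im\zeta|)$. So it is constant in $\zeta$, and letting $\zeta\to i\infty$ shows that it is diagonal. Since $\det\mathbf D=1$, we have $\mathbf D=e^{i\varphi(y)\sigma_3}$ with $\varphi$ real. The diagonal part of the equation for $\mathbf D_y$ shows that $\varphi$ is constant. The off-diagonal part gives $P=e^{-2i\varphi}P^0$.
\end{proof}

\subsection{The amplitude}

\begin{proposition}\label{p:amp}
As $t\to\infty$, $|\gamma(t)|\to W$ locally in measure on $\V$.
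\end{proposition}

\begin{proof}
Suppose not. Then there are times $t_n\to\infty$, a constant $c>0$, and sets $E_n$ of measure at least $c$, such that $||\gamma(t_n)|-W|\ge c$ on $a'(E_n)$. We may assume that the $E_n$ lie in a fixed compact subset of the interior of $I$.

\emph{Choice of a ray.} Choose $L_n\ge t_n^2$ so that $\sS^{L_n}(t_n)\to\sS_\infty$ in $L^1(I)$. Along a subsequence, the maximal function in $\lambda$ of the difference tends to zero almost everywhere. By the weak type bound for $\M$, the inequality
\begin{equation}\label{good}
\M(\su^2)(t_n,t_na'(\lambda))\le C/t_n
\end{equation}
fails only on a set of $\lambda\in I$ of measure $O(1/C)$.

Taking $C$ large and passing to a subsequence, we find $\lambda_0\in\bigcap E_n$ with the following properties. The bound \eqref{good} holds at $\lambda_0$, the above maximal function tends to zero there, $\lambda_0$ is a Lebesgue point of $\sS_\infty$, and $\fa_0=\fa_\infty(\lambda_0)$ is finite. We may also assume that $e^{-it_na(\lambda_0)}\fb_\infty(\lambda_0)\to\fb_0$.

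\emph{Rescaling.} Let $\kappa_n=(t_na''(\lambda_0))^{-1/2}$ and $x_n=t_na'(\lambda_0)$. Put $x=x_n+y/\kappa_n$ and $z=\lambda_0+\kappa_n\zeta$, and set
\[
P_n=\kappa_n^{-1}e^{-i\lambda_0x}u_b,\qquad\Psi_n=e^{i\lambda_0x\sigma_3/2}\,\Psi^{L_n}(x,z)\,e^{i(z-\lambda_0)x_n\sigma_3/2}.
\]
By \eqref{good}, $P_n$ is bounded in $L^2_{loc}$, so we may assume that $P_n\rightharpoonup P$. The rescaled $\theta,p_3,\tilde p_3$ tend to zero in $L^1_{loc}$. Hence the transfer matrices in $y$ converge, locally uniformly in $(y,\zeta)$, to those for $P$.

We have
\[
\Psi_ne^{i\zeta y\sigma_3/2}=\frac1{1-w_-w_+}\begin{pmatrix}1&e^{i\lambda_0x}w_+\\e^{-i\lambda_0x}w_-&1\end{pmatrix}\begin{pmatrix}e^{-\Phi_+}&0\\0&e^{-\Phi_-}\end{pmatrix}.
\]
By \eqref{w-pt}, \eqref{Phi} and \eqref{good}, this is $O(1+1/\Im\zeta)$ at $y=0$. For bounded $\Im\zeta$, the equation extends this bound to each $y$. For large $\Im\zeta$, the second bound in \eqref{w-pt} gives $|w_\pm|\lesssim_y(\Im\zeta)^{-1/2}$. Also $\partial_{\bar\zeta}\Psi_n\to0$ uniformly on bounded sets. So a subsequence converges locally uniformly to a holomorphic $\Psi$, which has the bounds required in Lemma~\ref{l:rigid}.

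\emph{The boundary values.} By $(*)$, the boundary values of $\Psi_n$ converge as distributions. By Lemma~\ref{l:real}(a) and \eqref{good}, they are bounded in $L^2_{loc}$. They satisfy \eqref{jump} with $\fb$ replaced by $\fb e^{i(\lambda-\lambda_0)x_n}$.

The coefficients in this relation are bounded. By the choice of $\lambda_0$, they converge locally in measure to those given by $\fa_0$ and $\fb_0e^{-i\zeta^2/2}$. Hence the jump relation passes to the limit. Similarly, $\det\Psi=\lim1/\fa$ is bounded and holomorphic with boundary values $1/\fa_0$, so it equals $1/\fa_0$.

Lemma~\ref{l:rigid} now gives $P=\alpha e^{iy^2/2}$, with $|\alpha|^2=\nu(\lambda_0)$.

\emph{Testing.} Let $v=a'(\lambda_0)$. For bounded $y$,
\[
t_n\phi(x/t_n)=\lambda_0x-t_na(\lambda_0)+y^2/2+o(1).
\]
Also $\la u_b,\mathbf u_v\ra=b(\lambda_0)\gamma+O(\M\su(x_n))$. Therefore
\[
|\gamma(t_n,v)|\to\frac{|\alpha|}{b(\lambda_0)}\int\chi_0\big(\sqrt{a''(\lambda_0)}\,y\big)dy=\frac{|\alpha|}{\sqrt{q_0(\lambda_0)}}=W(v).
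\]
This contradicts $\lambda_0\in E_n$.
\end{proof}

\subsection{The approximate profile}
We now prove parts a) and b) of Theorem~\ref{t:main}. Let $\mathsf w(t,v)=t^{1/2}u(t,tv)e^{-it\phi(v)}$. Then $\gamma$ is the convolution of $\mathsf w$ with $\sqrt t\,\chi_0(\sqrt t\,\cdot)$. By Fatou's lemma, Proposition~\ref{p:amp} and \eqref{mass},
\[
\|W\|_{L^2}\le\liminf\|\gamma\|_{L^2(\V)}\le\limsup\|\mathsf w\|_{L^2}\le\lim\|u\|_{L^2}=\|W\|_{L^2}.
\]
So all these norms have the same limit. It follows that $|\gamma|\to W$ in $L^2$, and that the mass of $u$ outside $t\V$ tends to zero. Since $\chi_0$ is a probability density, Plancherel's theorem gives
\begin{equation}\label{slow}
\int\min(1,k^2/t)\,|\hat{\mathsf w}(t,k)|^2dk\lesssim\|\mathsf w\|_{L^2}^2-\|\gamma\|_{L^2}^2\to0 .
\end{equation}
Hence $\|\mathsf w-\gamma\|_{L^2}\to0$. This proves a) and b).

\subsection{The asymptotic equation}
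It remains to prove c). We use the equation for $w$ in \eqref{time}, whose nonlinear terms are at most quadratic in $u_b$ at leading order. By b), it suffices to prove convergence for almost every $v$, along a subsequence of any given sequence $t_n\to\infty$. We may assume that $W(v)>0$.

Let $\lambda=\xi_v$, $\nu=\nu(\lambda)$ and $\kappa=(t_na''(\lambda))^{-1/2}$. Put $t=rt_n$ with $r\in[1,\tau]$, and $x=vt+y/\kappa$. Define
\[
P_n=\kappa^{-1}e^{-i(\lambda x-a(\lambda)t)}u_b,\qquad w_n=e^{-i(\lambda x-a(\lambda)t)}w(t,x,\lambda+i\kappa).
\]
We will compare $P_n$ with $c_n(r)P^0$, where
\[
P^0=\sqrt\nu\,r^{-1/2-i\nu}e^{iy^2/(2r)},\qquad c_n(r)=r^{i\nu}e^{i\arg\gamma(rt_n,v)}.
\]

By \eqref{slow}, translating $\mathsf w$ by $O(t^{-1/2})$ changes it by $o(1)$ in $L^2$. In particular $u(x-h)-e^{-ih\xi_{x/t}}u(x)\to0$ in $L^2$ for each fixed $h$, on compact velocity ranges. Using also the $H^N$ bound, we get $u_b-b(\xi_{x/t})u\to0$ and $\se|_{\lambda=\xi_{x/t}}\to0$ in the same sense.

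We also need the defect $d$. By \eqref{contr}, it has a majorant $d^\sharp$, independent of $\lambda$, with
\[
t_n^{-1}\int_{t_n}^{\tau t_n}\!\!\int d^\sharp\,dx\,dt\lesssim t_n^{-1/2}\int_{t_n}^{\tau t_n}\!\!\int(\su^5+\sff)(1+t_n^{1/2}\A)\,dx\,dt\to0 .
\]
Here we used $\iint\su^5\lesssim t_n^{1/4}$, which follows by interpolating between $L^2$ and $L^6$.

Average these bounds over $v$ and pass to a subsequence. For almost every $v$ we obtain, on compact sets in $(r,y)$,
\begin{equation}\label{conv}
P_n-c_nP^0\to0\ \text{ in }L^2,\qquad\kappa^{-1}(\se+\su^2)+\kappa^{-2}(\se\,\su+\su^3+|d|)\to0\ \text{ in }L^1 .
\end{equation}
We may also arrange that the limits for $P_n$ and $\kappa^{-1}\su^2$ hold at the two fixed times $r=1$ and $r=\tau$.

By \eqref{ric}, \eqref{time} and \eqref{taylor}, the pair $(P_n,w_n)$ solves
\begin{equation}\label{limit}
w_y=P-w-\bar Pw^2,\qquad w_r=\tfrac i2\big[P_y-P+w-2|P|^2w+(\bar P_y+\bar P)w^2\big],
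\end{equation}
up to errors which tend to zero in $L^1_r$ when tested in $y$. For the terms of the form $w^2\partial_x\sE_1$ we first integrate by parts, use the equation for $w_y$, and then apply \eqref{conv}. The term $w^2\bar P_y$ is interpreted in the same way.

Let $w^0$ be the solution to the first equation in \eqref{limit}, for $P=P^0$, with values in the unit disc. The function $P^0$ solves $iP_r+\frac12P_{yy}=|P|^2P$, which is the compatibility condition for \eqref{limit}. By \eqref{contr}, $w^0$ therefore solves the second equation as well.

The system \eqref{limit} is invariant under $(P,w)\mapsto(cP,cw)$ for $|c|=1$. At fixed $r$, the functions $\bar c_nw_n$ are locally equicontinuous in $y$, and their limits are disc valued solutions to the first equation with $P=P^0$. By uniqueness, $w_n-c_nw^0\to0$ locally in measure in $(r,y)$, and locally uniformly in $y$ at $r=1,\tau$.

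Since $w^0$ vanishes on no interval, we can choose a smooth $\varphi(r,y)$, compactly supported in $y$, with $\int w^0\varphi\,dy=1$ for all $r$. Testing the second equation with $\varphi$ gives
\[
c_n(\tau)-c_n(1)=\int w_n\varphi\,dy\,\Big|_{r=1}^{r=\tau}+o(1)=\int_1^\tau c_n(r)\,\frac d{dr}\Big(\int w^0\varphi\,dy\Big)dr+o(1)=o(1).
\]
Thus $\gamma(\tau t_n,v)-\tau^{-i\nu}\gamma(t_n,v)\to0$. Since $\nu=q_0(\xi_v)W(v)^2$, this is part c). The proof of Theorem~\ref{t:main} is complete.\qed

\end{document}
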